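\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,array,longtable}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cond}[Thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
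\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcX}{\mathcal{X}}

\title[Solidity of Fano 3-fold WCIs of higher index]{Birational solidity of Fano threefold weighted complete intersections of codimension two and higher index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14E08, 14N35}
\keywords{Fano variety; Birational solidity; Torsion order; Gromov--Witten invariant}

\begin{document}

\begin{abstract}
Let $X_{d_1,d_2}$, $d_1 \le d_2$, be an arbitrary quasismooth Fano threefold weighted complete intersection of index $\iota \ge 2$. We prove that it is birationally solid if $d_2 \ge 7\iota$, and that it is birational to a conic bundle if and only if $d_2 < 3\iota$. We decide birational solidity for every member of $33$ of the $40$ families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec:intro}

Varieties are complex unless another ground field is named. Fano $3$-folds are $\mbQ$-factorial and terminal, and WCI stands for well-formed weighted complete intersection. A quasismooth Fano $3$-fold WCI $X$ has class group $\mbZ$, and its \textit{index} is the integer $\iota$ with $\mcO_X(-K_X) \cong \mcO_X(\iota)$. Following \cite{AO}, we call $X$ \textit{birationally solid} if every Mori fiber space birational to $X$ has a point as its base. This rules out conic bundles and del Pezzo fibrations, and hence also rationality.

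For quasismooth weighted hypersurfaces, solidity was settled by Corti--Pukhlikov--Reid \cite{CPR} and Cheltsov--Park \cite{CP} in index $1$, and by Okada \cite{OkSolid} in higher index. In codimension $2$ there are $40$ families of index at least $2$. Duarte Guerreiro \cite{DG23} showed that the members of $18$ of them are not solid, and conjectured that the members of the other $22$ are \cite[Conjecture~1.8]{DG23}. Okada \cite{Ok25} proved this for one family: every quasismooth $X_{12,14} \subset \mbP(1,2,3,4,7,11)$ is solid, and has exactly one other Mori fiber space model. See \cite{DGO} for a survey. Our result concerns all $40$ families and makes no generality assumption.

\begin{Thm} \label{mainthm}
Let $X = X_{d_1,d_2}$, $d_1 \le d_2$, be a quasismooth Fano $3$-fold WCI of codimension $2$ and index $\iota \ge 2$.
\begin{enumerate}
\item If $d_2 \ge 7\iota$, then $X$ is birationally solid.
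\item If $d_2 \ge 5\iota$, then $X$ is not birational to a del Pezzo fibration of degree at least $2$.
\item $X$ is birational to a conic bundle if and only if $d_2 < 3\iota$. In particular, $X$ is irrational if $d_2 \ge 3\iota$.
\item $X$ is not birationally solid if $d_2 < 5\iota$, or if it is one of
\begin{align*}
X_{10,12} &\subset \mbP(1,2,3,4,5,9), & X_{10,12} &\subset \mbP(2,3,3,4,5,7), \\
X_{12,15} &\subset \mbP(1,3,4,5,6,11), & X_{18,20} &\subset \mbP(4,5,6,7,9,11).
\end{align*}
\end{enumerate}
\end{Thm}

Part (1) applies to the family of \cite{Ok25} and to the following ten:
\begin{align*}
X_{10,14} &\subset \mbP(1,2,2,5,7,9), & X_{10,14} &\subset \mbP(2,2,3,5,7,7), \\
X_{12,14} &\subset \mbP(2,2,3,5,7,9), & X_{12,14} &\subset \mbP(2,3,4,5,7,7), \\
X_{14,16} &\subset \mbP(1,2,5,7,8,9), & X_{14,16} &\subset \mbP(2,3,4,5,7,11), \\
X_{14,18} &\subset \mbP(2,2,3,7,9,11), & X_{18,20} &\subset \mbP(2,4,5,7,9,13), \\
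X_{18,20} &\subset \mbP(2,5,6,7,9,11), & X_{18,22} &\subset \mbP(2,2,5,9,11,13).
\end{align*}
We do not determine their Fano models. Part (4) applies to $22$ families, against $18$ in \cite{DG23}, so the conjecture fails for at least four families. Solidity remains undecided for the seven families marked $*$ in Table~\ref{tab:deg}. For these, (2) and (3) leave only del Pezzo fibrations of degree $1$ to be considered.

Instead of classifying Sarkisov links, we use the following criterion, which carries information from very general members of a family to all members. Here $\Tor$ is the torsion order, recalled in \S\ref{sec:tor}.

\begin{Thm} \label{thm:crit}
Let $\mcX \to B$ be a smooth projective family of rationally connected $3$-folds over a smooth irreducible variety, and let $p$ be a prime. Suppose that $p$ divides $\Tor(\mcX_b)$ for a Zariski dense set of $b \in B(\mbC)$. Then the following hold for every fiber $X$.
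\begin{enumerate}
\item If $p \ge 3$, then $X$ is not birational to a conic bundle.
\item If $p \ge 5$, then $X$ is not birational to a del Pezzo fibration of degree at least $2$.
\item If $p \ge 7$, then $X$ is not birational to any del Pezzo fibration.
\end{enumerate}
\end{Thm}

The proof shows that certain Gromov--Witten invariants are divisible by $p$ on every blowup of every fiber, whereas a fibration yields one that is not. Invariants with a point insertion were used in birational geometry by Hu--Li--Ruan \cite{HLR}. We rely on Iritani's blowup formula \cite{Iri}, which also underlies the theory of atoms \cite{KKPY} and its application to conic bundles \cite{CKPZ}. Our integrality lemma is an algebraic relative of the integral Euler classes of Fukaya--Ono, Parker and Bai--Xu (see \cite{BX}), and its proof is in the spirit of destackification \cite{Ber}. To find primes dividing the torsion order we use the differential forms of Koll\'ar \cite{Kol} as in \cite{Tot} and \cite{CL}, together with Schreieder's idea \cite{Sch} of asking only that the obstruction vanish on the boundary.

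In \S\ref{sec:prelim} we prove two lemmas on virtual classes and blowups. Theorem~\ref{thm:crit} is proved in \S\ref{sec:excl}, and it is applied to WCIs in \S\ref{sec:pf}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Torsion order and point--curve invariants} \label{sec:tor}

Let $W$ be a smooth projective rationally connected $3$-fold. Put $K = \mbC(W)$, let $\delta \in W(K)$ be the generic point, and choose $o \in W(\mbC)$. The \textit{torsion order} $\Tor(W)$ is the order of $\delta - o$ in $\CH_0(W_K)$. It is finite and is a birational invariant \cite{CL}.

\begin{Def}
The \textit{point--curve invariants} of $W$ are the genus $0$ Gromov--Witten invariants
\[
\langle \pt, \gamma_1, \dots, \gamma_n \rangle_\beta, \qquad n \ge 1, \quad \gamma_i \in H^4(W,\mbZ), \quad \beta \in H_2(W,\mbZ).
\]
\end{Def}

Such an invariant vanishes unless $-K_W \cdot \beta = n+2$. The set of point--curve invariants is unchanged by smooth projective deformations. It is also unchanged by the flop of disjoint $(-1,-1)$-curves, since such a flop preserves all invariants whose class is not supported on the flopping curves \cite[Theorem~A]{LR}.

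\subsection{Integral virtual cycles}

In this subsection $K$ is any field containing $\mbC$.

\begin{Def}
A \textit{chart} over $K$ consists of the following data:
\begin{itemize}
\item a split torus $T$ acting with finite stabilizers on a smooth separated $K$-scheme $U$ of finite type;
\item an invariant closed subscheme $Z \subset U$, with ideal $I$, such that $[Z/T]$ is proper;
\item an equivariant vector bundle $E$ on $Z$ and an equivariant surjection $E^\vee \to I/I^2$.
\end{itemize}
The complex $E^\vee \to \Omega_{[U/T]}|_{[Z/T]}$ is a perfect obstruction theory, and it defines a class $[Z/T]^\vir$. For a finite subgroup $A \subset T$, the fixed parts $U^A$, $Z^A$, $E^A$ again form a chart. A class on $[Z^A/T]$ is \textit{tautological} if it is a polynomial in the first Chern classes of characters of $T$ and in the components, including the rank, of the Chern characters of the $A$-eigenbundles of $T_U$ and $E$. The chart is \textit{clean} if, for every $A \ne 1$, all tautological classes have integral $0$ over $[Z^A/T]^\vir$.
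\end{Def}

\begin{Lem} \label{lem:integral}
For a clean chart of virtual dimension $0$, the degree of $[Z/T]^\vir$ is the degree of a $0$-cycle with integer coefficients on the coarse space $Z/T$.
\end{Lem}

\begin{proof}
This is clear if $T$ acts freely. Otherwise choose a stabilizer of maximal order and a subgroup $\mu \cong \mu_\ell$ of it, with $\ell$ prime. We construct a clean chart with the same degree and smaller stabilizers.

Cover $U$ by $T$-invariant affine open sets $\Spec R$, and write $R = \bigoplus_{i=0}^{\ell-1} R_i$ and $I = \bigoplus_{i=0}^{\ell-1} I_i$ for the decompositions under $\mu$. Let $R' \subset R[s^{\pm 1}]$ be the subalgebra generated by $u = s^\ell$ and the $s^{-i}R_i$, and let $I'$ be its ideal generated by the $s^{-i}I_i$. These glue to schemes $Z' \subset U'$, affine over $U/\mu$. The grading $\deg s = -1$ gives an action of $T \times \mbG_m$. A diagonally embedded copy of $\mu$ acts trivially, and the quotient torus $T'$ fits into an exact sequence
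\[
1 \to \mbG_m \to T' \to T/\mu \to 1.
\]

Away from $U^\mu$ the function $u$ is invertible and $U' = (U \times \mbG_m)/\mu$. Near a point of $U^\mu$, choose \'etale coordinates consisting of invariants $y_j$ and eigenfunctions $x_j$ of weights $0 < e_j < \ell$. Then $y_j$, $x'_j = s^{-e_j}x_j$ and $u$ are \'etale coordinates on $U'$. Thus $U'$ is smooth.

Choose local frames of $E^\vee$ consisting of eigenvectors $\epsilon_j$ of weights $0 \le b_j < \ell$, and lift their images in $I/I^2$ to $\sigma_j \in I_{b_j}$. The elements $s^{-b_j}\sigma_j$ generate $I'/I'^2$ and do not depend on the lifts. If $\epsilon_j = \sum g_{jk}\tilde\epsilon_k$ is a change of frame, then $s^{\tilde b_k - b_j}g_{jk}$ is a well-defined element of $R'/I'$, because $|b_j - \tilde b_k| < \ell$. These transition functions define a $T'$-equivariant bundle $E'$ on $Z'$ with a surjection $E'^\vee \to I'/I'^2$.

Let $U_+ = (u \ne 0)$, and let $U_-$ be the complement of the common zeros of the functions of positive degree. Put $Z_\pm = Z' \cap U_\pm$. The stacks $[Z_\pm/\mbG_m]$ are the two GIT quotients of $Z'$, and both are proper over $Z/\mu$. We thus get two charts whose coarse spaces map to $Z/T$. The first is equivalent to the given one.

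We compare them by $\mbG_m$-wall crossing, that is, by virtual localization \cite{GrP} on the master space $[(Z' \times \mbP^1)^{s}/T']$; see \cite{KL}. We do this for the part fixed by a finite subgroup $A' \subset T'$, possibly trivial. Let $A \subset T$ be the preimage of the image of $A'$ in $T/\mu$. The $\mbG_m$-fixed locus of $Z'^{A'}$ is $Z^A$, with fixed obstruction bundle $E^A$. For a tautological class $\alpha$, the difference
\[
\int_{[Z_+^{A'}/T']^\vir} \alpha - \int_{[Z_-^{A'}/T']^\vir} \alpha
\]
is therefore a multiple of the residue of $\int_{[Z^A/T]^\vir} \alpha/e(N^\vir)$. Along $Z^A$, the bundles $T_{U'}$ and $E'$ are sums of characters and of twists of $A$-eigenbundles of $T_U$ and $E$. So this residue is a tautological integral, and it vanishes because $A \supset \mu$.

Taking $A' = 1$ shows that the two charts have the same degree. If $A' \ne 1$, then either $Z_+^{A'}$ is empty, or $A' \subset T$ and $[Z_+^{A'}/T'] = [Z^{A'}/T]$. Hence the chart $U_-$ is clean.

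The stabilizers on $U_- \cap U_+$ are those on $U \setminus U^\mu$. A point of $U_-$ with $u = 0$ lies over some $x \in U^\mu$. Its stabilizer maps into $T_x/\mu$, with kernel contained in some $\mu_{e_j}$, so its order is less than $|T_x|$. Only finitely many subgroups occur as stabilizers. We conclude by induction on the maximal order of a stabilizer and on the number of stabilizers of that order.
\end{proof}

\subsection{Blowups along curves}

Fix a smooth projective $3$-fold $V$ and an integer $g \ge 0$. Let $C \subset V$ be a smooth connected curve of genus $g$ and class $c$. Its normal bundle has degree $\nu = -K_V \cdot c + 2g - 2$. Let $\pi \colon \tilde V \to V$ be the blowup along $C$, with exceptional divisor $E$, and let $f$ be a fiber of $E \to C$. We identify $H^{\mathrm{ev}}(\tilde V)$ with $H^{\mathrm{ev}}(V) \oplus \langle E, f \rangle$, and a curve class $\beta$ with the pair $(\pi_*\beta, E \cdot \beta)$. This lets us compare the invariants of different blowups.

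\begin{Lem} \label{lem:universal}
Fix $n \ge 1$ and $\gamma_1, \dots, \gamma_n \in H^4(V,\mbZ) \oplus \mbZ f$. There are rational functions $P_{j,\alpha,k}$ on $H_2(V,\mbC)$, indexed by $j \ge 0$, $\alpha \in H_2(V,\mbZ)$ and $k \in \mbZ$, with the following properties.
\begin{enumerate}
\item $P_{j,\alpha,k} = 0$ unless $\alpha$ is effective or zero.
\item For every smooth connected curve $C$ of genus $g$, these functions are regular at $c$, and
\begin{equation} \label{eq:universal}
\langle \pt, \gamma_1, \dots, \gamma_n \rangle^{\tilde V}_{(b,k)} = \sum_{j \ge 0} (-1)^{j\nu} P_{j,\,b-jc,\,k-j\nu}(c).
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
We recall Iritani's reconstruction theorem \cite[Theorem~5.18 and \S5.8]{Iri}, which is restated in \cite[\S\S2--3]{IriN}. It preserves parity, and we use only even cohomology. Let $M_Y$ denote the fundamental solution of the quantum connection of $Y$. It is a series in $z^{-1}$, and the coefficient of $z^{-1}$ is the Hessian of the genus $0$ potential. Embed the Novikov rings of $\tilde V$ and $C$ in $\mbC(\!(q^{-1})\!)[\![Q]\!]$ by $\tilde Q^{(b,k)} = Q^bq^{-k}$ and $Q_C = Q^cq^{-\nu}$.

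The theorem provides explicit classes $\tau^\circ$ on $V$ and $\varsigma^\circ = -q + \pi\sqrt{-1}\,c_1(N_{C/V})$ on $C$, and an explicit isomorphism $\Psi^\circ \colon H^*(\tilde V) \to H^*(V) \oplus H^*(C)$ over $\mbC[z](\!(q^{-1})\!)$. Set
\[
M = e^{-\tau^\circ/z}M_V(\tau^\circ + t) \oplus e^{-\varsigma^\circ/z}M_C(\varsigma^\circ + s),
\]
and take the Birkhoff factorization $(\Psi^\circ)^{-1}M = M'\Psi^{-1}$, where $M' = \mathrm{id} + O(z^{-1})$ and $\Psi$ has no negative powers of $z$. The theorem says that $M'1 = 1 + \tilde\tau z^{-1} + O(z^{-2})$ defines an invertible change of variables $(t,s) \mapsto \tilde\tau$, and that
\[
M' = (M_{\tilde V}|_{Q = \tilde\tau = 0})^{-1}M_{\tilde V}(\tilde\tau).
\]
Classes with $b = 0$ have no nonzero point--curve invariants. So the left hand side of \eqref{eq:universal} is obtained by taking a fixed derivative of a fixed entry of the $z^{-1}$-term of $M'$ at $\tilde\tau = 0$, and then the coefficient of $Q^bq^{-k}$.

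The formulas for $\tau^\circ$ and $\Psi^\circ$ (\cite[\S5.8.1]{Iri}, or the proof of \cite[Lemma~10]{IriN}) involve $C$ only through restriction to $C$, pushforward from $C$, and $c_1(N_{C/V})$. Hence their coefficients are polynomials in $c$. By the string and divisor equations, the second block of $M$ is $M_C(s)$ with $Q_C$ replaced by $S = (-1)^\nu Q^cq^{-\nu}$. As a series in $s$ and $S$, it depends only on $g$.

Now regard $S$ and $c$ as independent variables, and carry out the factorization and the change of variables order by order in $Q, S, t, s$. The only nonconstant divisions are by the leading coefficients of $\det \Psi^\circ$ and of the Jacobian at $Q = S = t = s = 0$. These are polynomials in $c$, and by the theorem they do not vanish at the class of any $C$. Let $P_{j,\alpha,k}$ be the coefficient of $S^jQ^\alpha q^{-k}$ in the resulting series. Substituting the value of $S$ gives \eqref{eq:universal}.
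\end{proof}

\section{Exclusion of conic bundles and del Pezzo fibrations} \label{sec:excl}

In this section $V$ and $W$ are smooth projective rationally connected $3$-folds, and $p$ is a fixed prime. We study the following condition on $W$.

\begin{Cond} \label{cond}
Every point--curve invariant of $W$ lies in $p\mbZ_{(p)}$.
\end{Cond}

\begin{Prop} \label{prop:tor}
Every point--curve invariant of $W$ is an integer multiple of $\Tor(W)$.
\end{Prop}

\begin{proof}
By \cite{Voi}, $H^4(W,\mbZ)$ is generated by classes of curves. So it is enough to treat
\[
N = \langle \pt, [\Gamma_1], \dots, [\Gamma_n] \rangle_\beta, \qquad -K_W \cdot \beta = n+2,
\]
where the $\Gamma_i \to W$ are normalizations of irreducible curves. Let $\mcM$ be the stack over $K = \mbC(W)$ of stable maps $f \colon (C, x_0, \dots, x_n) \to W$ of genus $0$ and class $\beta$ with $f(x_0) = \delta$, together with lifts of $f(x_i)$ to $\Gamma_i$. Its virtual class has degree $N$.

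\textit{Step 1: fixed loci.} Let $A \ne 1$ be a finite abelian group, and let $\mcM^A$ be the stack of objects of $\mcM$ with a faithful action of $A$. We claim that the invariant part of the obstruction theory gives $[\mcM^A]^\vir = 0$ with rational coefficients.

Let $\mathfrak M$ be the smooth Artin stack of pointed prestable curves of genus $0$, stably labelled by effective curve classes \cite{Cos}. The stack $\mathfrak M^A$ of such curves with a faithful $A$-action is smooth. Fix a connected component of it that meets the image of $\mcM^A$. A node persists over this component exactly when its stabilizer acts nontrivially on its smoothing parameter. After a finite \'etale cover we may label these nodes. Their images cut $C/A$ into pieces $C_v$. Let $\beta_v$ be the class of $C_v$, and let $m_v$ be the degree of $C \to C/A$ over $C_v$, so that $\beta = \sum m_v\beta_v$. Some $v$ has $\beta_v \ne 0$ and $m_v > 1$. Otherwise $A$ would act trivially on all noncontracted components, and then on $C$ by stability.

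Stabilizing $C/A$ gives a labelled tree $\tau$ and a morphism to the smooth stack $\mathfrak M_\tau$ of curves glued according to $\tau$. Let $\mcM_\tau \to \mathfrak M_\tau$ be the stack of stable maps from these curves that satisfy our incidence conditions. An invariant map $f$ is the same as a map $\bar f \colon C/A \to W$, and
\[
R\Gamma(C, f^*T_W)^A = R\Gamma(C/A, \bar f^*T_W).
\]
Thus the part of $\mcM^A$ under consideration is a base change of $\mcM_\tau$, compatibly with the relative obstruction theories. Its virtual class is therefore a virtual pullback \cite{Man} of $[\mcM_\tau]^\vir$.

If $-K_W \cdot \beta_v < 0$ for some $v$, then $[\mcM_\tau]^\vir = 0$. Indeed, the factor at $v$ is pulled back from the virtual class of $\overline M_{0,0}(W,\beta_v)$, which has negative dimension. Otherwise the virtual dimension of $\mcM_\tau$ is
\[
\sum_v (1 - m_v)(-K_W \cdot \beta_v) - \#\{\text{edges of } \tau\}.
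\]
This is negative if $\tau$ has an edge. If it has none, then $\beta = m_v\beta_v$ with $m_v > 1$, and the dimension is negative since $-K_W \cdot \beta > 0$. This proves the claim.

\textit{Step 2: a clean chart.} Embed $W$ in $\mbP^r$. Then $\mcM$ is a closed substack of the smooth stack
\[
\mcU = \big(\overline M_{0,n+1}(\mbP^r, \deg\beta) \times \Gamma_1 \times \dots \times \Gamma_n\big)_K.
\]
Since $N_{W/\mbP^r}$ is globally generated, the derived enhancement of $\mcM$ is a quasi-smooth closed substack of $\mcU$. Its conormal bundle surjects onto the conormal sheaf of $\mcM$ and defines $[\mcM]^\vir$.

The stack $\mcU$ is a global quotient with projective coarse space. Choose a vector bundle on it, of rank $e$ say, on which all stabilizers act faithfully. Let $L_1, \dots, L_e$ be the tautological line bundles on its flag bundle, and let $U$ be the associated torsor under $T = \mbG_m^e$. A finite group of triangular matrices embeds in its diagonal, so $U$ has no stabilizers. It is affine over the coarse space of the flag bundle, hence is a separated scheme. Let $Z \subset U$ be the preimage of $\mcM$. Add $\bigoplus L_i^{\oplus (e-i)}$ to the obstruction bundle, with the zero map to $I/I^2$.

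The Euler class of the added bundle has degree $\pm 1$ on a flag variety, so this chart has degree $\pm N$. For $1 \ne A \subset T$, the stack $[Z^A/T]$ is open and closed in the bundle of $A$-invariant flags over $\mcM^A$. Its virtual class is an Euler class times the pullback of $[\mcM^A]^\vir$. So the chart is clean by Step~1. By Lemma~\ref{lem:integral}, the coarse space of $\mcM$ carries a $0$-cycle $\zeta$ of degree $N$ with integer coefficients.

\textit{Step 3: rational equivalence.} Consider a closed point of the coarse space, with residue field $L$, and the corresponding stable map over $\overline L$. There is a unique chain of components from $x_0$ to $x_1$. Hence the image curve of each noncontracted member of the chain is defined over $L$, and so are the two points of its normalization at which the chain enters and leaves. It follows that $f(x_0)$ and $f(x_1)$ are rationally equivalent on $W_L$.

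Therefore $N\delta$ is rationally equivalent to the image of $\zeta$ under evaluation at $x_1$, which comes from a divisor of degree $N$ on $(\Gamma_1)_K$. Every rational map from $W$ to the Jacobian of $\Gamma_1$ is constant, so this divisor is equivalent to one defined over $\mbC$. As $\CH_0(W) = \mbZ$, we get $N(\delta - o) = 0$.
\end{proof}

The centers of a sequence of blowups of one fiber need not deform to nearby fibers. We now reduce to centers that do.

\begin{Def}
A smooth connected curve $C \subset V$ is \textit{flexible} if $H^1(C, N_{C/V}(-x-y)) = 0$ for all $x, y \in C$. A \textit{tower} over $V$ is a $3$-fold obtained from $V$ by a possibly empty sequence of blowups at points and smooth connected curves. It is \textit{flexible} if all these curves are flexible.
\end{Def}

The relative Hilbert scheme is smooth at a flexible curve, and flexibility is an open condition. So a flexible tower over one fiber of a smooth projective family extends, over an \'etale neighborhood, to a family of flexible towers.

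\begin{Lem} \label{lem:one}
If $\Bl_CV$ satisfies \emph{Condition~\ref{cond}} for every flexible curve $C$, then it does so for every smooth connected curve $C$.
\end{Lem}

\begin{proof}
Let $C$ have genus $g$ and class $c$. Fix a family of very free rational curves, of class $\theta$, whose members pass through general points of $C$ in general directions. For $N \gg 0$, the union of $C$ and $N$ general such curves is smoothable, and its normal bundle has no $H^1$ after twisting down by $g+2$ fixed points of $C$ \cite[\S2.1]{GHS}. A general smoothing $C_N$ has genus $g$ and class $c_N = c + N\theta$. It is flexible, since a divisor of degree $g+2$ on $C_N$ is equivalent to an effective divisor containing any two given points.

Let $\mathcal N$ consist of $0$ and of the even $N > 0$ for which we have $C_N$. Fix insertions, and take the functions of Lemma~\ref{lem:universal}. We show by induction on $j$ that
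\[
P_{j,\alpha,k}(c_N) \in p\mbZ_{(p)} \qquad \text{for all } \alpha,\ k \text{ and } N \in \mathcal N.
\]
Fix $\alpha$ and $k$, and apply \eqref{eq:universal} to $C_N$ and the class $(\alpha + jc_N,\ k + j\deg N_{C_N/V})$. For large $N$ the terms of index greater than $j$ vanish, because $\alpha - ic_N$ has negative degree for $i \ge 1$. The terms of index less than $j$ lie in $p\mbZ_{(p)}$ by induction, and so does the sum by hypothesis. This proves the assertion for all large $N \in \mathcal N$.

In particular the rational function $N \mapsto P_{j,\alpha,k}(c_N)$ takes rational values at infinitely many integers, so it is defined over $\mbQ$. It has no pole on $\mathcal N$, hence is $p$-adically continuous there. Each $N \in \mathcal N$ is the $p$-adic limit of the integers $N + 2p^m$, so the assertion holds on all of $\mathcal N$. The lemma follows from the case $N = 0$ and \eqref{eq:universal}.
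\end{proof}

\begin{Prop} \label{prop:tower}
If every flexible tower over $V$ satisfies \emph{Condition~\ref{cond}}, then so does every tower over $V$.
\end{Prop}

\begin{proof}
Call $V$ \textit{good} if it satisfies the hypothesis. It is enough to show that goodness is preserved by one blowup. This is clear if the center is a point or a flexible curve. Let $V$ be good, let $C \subset V$ be any smooth connected curve, and let $W$ be a flexible tower over $\tilde V = \Bl_CV$ with centers $Z_1, \dots, Z_m$. We prove that $W$ satisfies Condition~\ref{cond} by induction on $m$, for all $V$ and $C$ at once. The case $m = 0$ is Lemma~\ref{lem:one}.

By deformation invariance we may take each $Z_i$ general among its deformations. If $Z_1$ is a point, it lies off the exceptional divisor $E$. Then $W$ is a flexible tower of length $m-1$ over $\Bl_C(\Bl_{Z_1}V)$, and induction applies.

Suppose that $Z_1$ is a curve. By flexibility, the maps that evaluate its deformations at one point and at two distinct points are smooth. Hence $Z_1$ meets $E$ transversally. It meets each fiber of $E \to C$ at most once, since $E \times_C E$ has codimension $3$ in $\tilde V \times \tilde V$. So $Z_1$ maps isomorphically to a curve $\bar Z_1 \subset V$ that meets $C$ with distinct tangent lines. The curve $\bar Z_1$ is flexible because $N_{Z_1/\tilde V} \subset N_{\bar Z_1/V}$. Thus $V_1 = \Bl_{\bar Z_1}V$ is good.

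Let $C_1 \subset V_1$ be the proper transform of $C$. Then $\Bl_{Z_1}\tilde V$ and $\Bl_{C_1}V_1$ differ by the flop of one $(-1,-1)$-curve over each point of $C \cap \bar Z_1$. The general centers $Z_2, \dots, Z_m$ avoid the flopping curves. So $W$ differs by such a flop from a flexible tower of length $m-1$ over $\Bl_{C_1}V_1$, and induction applies again.
\end{proof}

We turn to fibrations. The next lemma records two known enumerative numbers.

\begin{Lem} \label{lem:count}
Let $F$ be a del Pezzo surface of degree $d$. Let $n_k$ be the sum of its genus $0$ Gromov--Witten invariants with $k-1$ point insertions, over all classes of anticanonical degree $k$. Then
\[
n_3 = 1248 = 2^5 \cdot 3 \cdot 13 \ \text{ if } d = 2, \qquad n_3 = 446400 = 2^6 \cdot 3^2 \cdot 5^2 \cdot 31 \ \text{ if } d = 1.
\]
\end{Lem}

\begin{proof}
For $d = 2$ we have $n_1 = 56$ and $n_2 = 126 + 12$. For $d = 1$ we have $n_1 = 240 + 12$ and $n_2 = 2160 + 240 \cdot 12 + 90$. Here $12$ counts nodal plane cubics and $90$ counts rational curves in $|-2K_F|$; see \cite{GoP}.

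Consider quantum multiplication by $h = -K_F$ with all Novikov variables equal to $1$. It commutes with the Weyl group. On the invariant subspace $\langle 1, h, \pt \rangle$ it is given by
\[
h \star h = d\,\pt + (n_1/d)h + 4n_2, \qquad h \star \pt = (4n_2/d)h + 3n_3,
\]
with characteristic polynomial $\lambda^3 - (n_1/d)\lambda^2 - 8n_2\lambda - 3dn_3$. On $h^\perp$ it is the scalar $\lambda$ with $\lambda a^2 = \sum_\ell (a \cdot \ell)^2$, where $\ell$ runs over the $(-1)$-curves. Thus $\lambda = -12$ for $d = 2$ and $\lambda = -60$ for $d = 1$. For dual bases $a_i$, $a^i$ of $h^\perp$, the class $\sum a_i \star a^i$ is a nonzero invariant eigenvector with this eigenvalue. So $\lambda$ is a root of the cubic, which gives $n_3$.
\end{proof}

\begin{Prop} \label{prop:fib}
Suppose that $V$ is birational to a conic bundle and $p \ge 3$, or to a del Pezzo fibration of degree at least $2$ and $p = 5$, or to a del Pezzo fibration and $p \ge 7$. Then some tower over $V$ violates \emph{Condition~\ref{cond}}.
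\end{Prop}

\begin{proof}
The base of the fibration is rational. So $V$ has a smooth projective model $V' \to \mbP^1$ whose generic fiber is a del Pezzo surface or a conic bundle over $\mbP^1$. There is a section through a general point of $V'$ (\cite{GHS}, \cite{KMM}). By blowing up general rational points of the generic fiber, we can lower the degree of a del Pezzo surface to any positive value, and arrange that a conic bundle has $r \ge 1$ singular fibers. In the latter case we also take $V'$ to have a morphism to $\mbP^1 \times \mbP^1$ inducing the conic bundle. Choose a tower $W$ over $V$ with a birational morphism $\rho \colon W \to V'$.

Let $F$ be a general fiber of $V' \to \mbP^1$, and let $x_0, \dots, x_n \in F$ be general points, $n \ge 1$. Degrees on $F$ will be anticanonical. We use the standard fact that an irreducible rational curve through $k \ge 1$ general points has degree at least $k+1$, and that in case of equality it is immersed with normal bundle $\mcO(k-1)$. Consider the stable maps of genus $0$ and degree $n+2$ to $F$ through $x_0, \dots, x_n$.

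If $F$ is a del Pezzo surface, every curve has positive degree. So each such map is the normalization of an irreducible curve, and there are $n_{n+2}$ of them.

If $F$ is a conic bundle, take $n \gg 0$ and consider only maps of degree $1$ over the base. Their image is a section together with components of fibers. Each $x_i$ off the section requires a smooth fiber, of degree $2$, and the degrees of sections are bounded below. So the image is a single section through all the points. Its class is determined by the component it meets in each singular fiber, and $2^{r-1}$ choices give the right parity of the degree. For $n \gg 0$ each of these classes moves in a linear system of dimension $n+1$. Hence there are exactly $2^{r-1}$ maps.

In both cases these curves are general members of families of free curves. They therefore avoid the finitely many points of $F$ over which $\rho$ is not an isomorphism. Let $\Gamma_i \subset W$ be the proper transform of a section through $x_i$, for $1 \le i \le n$. Consider the sum
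\[
\sum_\beta \langle \pt, [\Gamma_1], \dots, [\Gamma_n] \rangle^W_{\rho^!\beta},
\]
where $F \cdot \beta = 0$, $-K_{V'} \cdot \beta = n+2$ and, in the conic case, $\beta$ has degree $1$ over the second $\mbP^1$. Represent $\pt$ by $x_0$. A stable map satisfying these conditions projects to one of the curves above, so it is the lift of that curve. The lift has normal bundle $\mcO(n) \oplus \mcO$ and the $\Gamma_i$ are transversal to the fiber, so it contributes $1$. The sum is thus $n_{n+2}$ or $2^{r-1}$.

This settles the conic case. For del Pezzo fibrations take $n = 1$, with degree $2$ if $p = 5$ and degree $1$ if $p \ge 7$. By Lemma~\ref{lem:count} we are done unless $p = 31$.

For $p = 31$ we use degree $1$ and $n = 2$. The associativity equation with two point classes and two copies of $h$ reads
\[
n_4 = \sum_{i+j=4} i j\, n_in_j \left( ij\binom{0}{i-2} - i^2\binom{0}{i-1} \right) = 16n_2^2 - 3n_1n_3.
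\]
Here the first factor $ij$ is the average of $\beta_1 \cdot \beta_2$ under the Weyl group, for classes of degrees $i$ and $j$. Since $31$ divides $n_3$ but not $n_2 = 5130$, it does not divide $n_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
A flexible tower over $X$ deforms to a tower over some $\mcX_b$ with $p \mid \Tor(\mcX_b)$. So it satisfies Condition~\ref{cond} by Proposition~\ref{prop:tor}. By Proposition~\ref{prop:tower}, every tower over $X$ satisfies Condition~\ref{cond}. Now apply Proposition~\ref{prop:fib}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}} \label{sec:pf}

We use the list of the $40$ families in \cite{DG23}. Six of them have $d_2 < 3\iota$:
\begin{equation} \label{eq:six}
\begin{gathered}
X_{2,2} \subset \mbP^5, \quad X_{4,4} \subset \mbP(1,1,1,2,2,3), \quad X_{6,6} \subset \mbP(1,1,2,3,3,5), \\
X_{6,6} \subset \mbP(1,2,2,3,3,4), \quad X_{6,8} \subset \mbP(1,2,3,3,4,5), \quad X_{8,10} \subset \mbP(1,2,3,4,5,7).
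\end{gathered}
\end{equation}
The other $34$ appear in Table~\ref{tab:deg} below.

\subsection{Analysis of a hypersurface in characteristic $p$}

Let $k = \overline{\mbF}_p$, and let $L$ be the character lattice of $\mbG_m^3$ over $k$. Suppose that $\chi_0, \dots, \chi_4 \in L$ have the following properties.
\begin{enumerate}
\item[(a)] $\chi_0^{n_1 + \dots + n_4} = \chi_1^{n_1} \cdots \chi_4^{n_4}$ for some positive integers $n_i$.
\item[(b)] The characters $\chi_i/\chi_1$, $i = 2,3,4$, form a basis of $L/pL$.
\item[(c)] Any two of $\chi_1, \dots, \chi_4$ are linearly independent in $L/pL$.
\end{enumerate}
Put $\phi = \chi_1 + \dots + \chi_4$, and let $X^\circ$ be the smooth locus of $(Y^p = \phi) \subset \mbA^1 \times \mbG_m^3$. By \cite{CoP} it has a smooth projective compactification $\overline X$.

\begin{Lem} \label{lem:form}
There is a nonzero regular $2$-form on $\overline X$ whose pullback to the smooth locus of each prime divisor in $\overline X \setminus X^\circ$ is zero.
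\end{Lem}

\begin{proof}
By (b) there is a unique linear relation among $\chi_1, \dots, \chi_4$ in $L/pL$ whose coefficients $\lambda_i \in \mbF_p$ have sum $1$. By (c) at most one $\lambda_i$ is zero. Put $\xi_i = \chi_i/\phi$ for $0 \le i \le 4$. On the torus we have
\[
\dlog\phi = \sum_{j=2}^4 (\xi_j - \lambda_j)\dlog(\chi_j/\chi_1).
\]
This form spans the kernel of the pullback of rational $1$-forms to $\overline X$. It also shows that $X^\circ$ is the locus where some $\chi_j - \lambda_j\phi$ is nonzero. Consequently the form
\[
\eta = \xi_0\,\frac{\dlog(\xi_k/\xi_i) \wedge \dlog(\xi_l/\xi_i)}{\xi_j - \lambda_j}, \qquad \{i,j,k,l\} = \{1,2,3,4\},
\]
is nonzero on $\overline X$, is independent of the ordering up to sign, and is regular on $X^\circ$.

Let $D \subset \overline X \setminus X^\circ$ be a prime divisor, with valuation $v$ and local equation $\varpi$. Say that a form has \textit{order at least $m$} if it lies in $\varpi^m\Omega^\bullet(\log D)$ at the generic point of $D$. It is enough to show that $\eta$ has order at least $1$. Choose $j$ minimizing $m = v(\xi_j - \lambda_j)$. By (a), $v(\xi_0)$ is an average of $v(\xi_1), \dots, v(\xi_4)$ with positive weights.

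Suppose that $m \le 0$. Since $\xi_1 + \dots + \xi_4 = 1$, the minimum of $v(\xi_1), \dots, v(\xi_4)$ is $m$. If these four numbers were equal, all characters would be units by (b), and $v(\chi_j - \lambda_j\phi) = 0$. Then $D$ would meet $X^\circ$. So they are not all equal, and $\eta$ has order at least $v(\xi_0) - m \ge 1$.

Suppose that $m > 0$. Choose $i, k \ne j$ with $\lambda_i\lambda_k \ne 0$. Then $\xi_k/\xi_i$ is congruent to a nonzero constant modulo $\varpi^m$, so $\dlog(\xi_k/\xi_i)$ has order at least $m$. If all four coefficients are nonzero, the same holds for $\dlog(\xi_l/\xi_i)$, and $v(\xi_0) = 0$. If one of them is zero, then $v(\xi_0) > 0$. In both cases $\eta$ has order at least $1$.
\end{proof}

\subsection{Degeneration of the families}

In Table~\ref{tab:deg} the homogeneous coordinates are $x, z, t, v, w$, with the listed weights, and a sixth coordinate $y$ of weight $\iota$. We have $\deg wx = d_1$ and $\deg wz = d_2$. The prime $p$ is the largest of $3, 5, 7$ with $d_2 \ge p\iota$. Put $d = \deg xztv = d_2 + \deg x$. The monomials $M_0, \dots, M_4$ and the integers $n_i$ have the following properties, which can be checked directly in each row.
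\begin{enumerate}
\item[(i)] $M_1, \dots, M_4$ and $y^pM_0$ have degree $d$ and lie in the ideal $(x,z)$.
\item[(ii)] $M_1^{n_1} \cdots M_4^{n_4} = (xztv)^n$, where $n = n_1 + \dots + n_4$.
\item[(iii)] The exponent matrix of $M_1, \dots, M_4$ has determinant $\pm dn$, and $p \nmid n$.
\item[(iv)] The exponent vectors of $M_1/M_0, \dots, M_4/M_0$ are pairwise linearly independent modulo $p$.
\end{enumerate}

{\small
\begin{longtable}{ccllllc}
\caption{The families with $d_2 \ge 3\iota$} \label{tab:deg} \\
\hline
$\iota$ & $d_1,d_2$ & weights of $x,z,t,v,w$ & $M_1,\dots,M_4$ & $M_0$ & $n_1,\dots,n_4$ & \\ \hline
\endfirsthead
\hline
$\iota$ & $d_1,d_2$ & weights of $x,z,t,v,w$ & $M_1,\dots,M_4$ & $M_0$ & $n_1,\dots,n_4$ & \\ \hline
\endhead
\multicolumn{7}{l}{$p = 7$} \\
2 & $10,14$ & $1,5,2,7,9$ & $xv^2,\ z^3,\ zt^5,\ x^6tv$ & $x$ & $5,3,2,1$ & \\
2 & $10,14$ & $3,7,2,5,7$ & $xz^2,\ zv^2,\ zt^5,\ x^5t$ & $x$ & $1,3,1,1$ & \\
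2 & $12,14$ & $1,3,4,7,11$ & $xv^2,\ z^5,\ zt^3,\ x^5zv$ & $x$ & $4,1,3,1$ & \\
2 & $12,14$ & $3,5,2,7,9$ & $xv^2,\ z^2v,\ zt^6,\ x^4z$ & $x$ & $2,2,1,1$ & \\
2 & $12,14$ & $5,7,3,4,7$ & $xz^2,\ zv^3,\ zt^4,\ x^3v$ & $x$ & $1,1,1,1$ & \\
2 & $14,16$ & $5,7,1,8,9$ & $xv^2,\ z^3,\ x^4t,\ xt^8v$ & $z$ & $4,3,1,1$ & \\
2 & $14,16$ & $3,5,4,7,11$ & $zv^2,\ z^3t,\ xt^4,\ x^4v$ & $z$ & $2,1,1,1$ & \\
2 & $14,18$ & $3,7,2,9,11$ & $xv^2,\ z^3,\ xt^9,\ x^4v$ & $z$ & $4,3,1,1$ & \\
2 & $18,20$ & $5,7,4,9,13$ & $zv^2,\ z^3t,\ xt^5,\ x^5$ & $zt$ & $3,1,1,1$ & \\
2 & $18,20$ & $7,9,5,6,11$ & $xt^4,\ x^3v,\ z^3,\ zv^3$ & $xv$ & $1,1,1,1$ & \\
2 & $18,22$ & $5,9,2,11,13$ & $xv^2,\ z^3,\ x^5t,\ xt^{11}$ & $zt^2$ & $6,4,1,1$ & \\ \hline
\multicolumn{7}{l}{$p = 5$} \\
2 & $6,10$ & $1,5,2,3,5$ & $xz^2,\ zv^2,\ zt^3,\ x^8v$ & $x$ & $1,4,3,1$ & $*$ \\
2 & $8,10$ & $1,3,2,5,7$ & $xv^2,\ z^2v,\ zt^4,\ x^9t$ & $x$ & $4,5,3,1$ & $*$ \\
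2 & $8,10$ & $3,5,1,4,5$ & $xz^2,\ zv^2,\ zt^8,\ x^3v$ & $x$ & $2,3,1,2$ & $*$ \\
2 & $8,12$ & $1,5,3,4,7$ & $xt^4,\ z^2t,\ zv^2,\ x^9v$ & $x^3$ & $2,3,5,1$ & $*$ \\
2 & $10,12$ & $1,3,4,5,9$ & $zv^2,\ z^3t,\ xt^3,\ x^8v$ & $z$ & $5,2,3,1$ & \\
2 & $10,12$ & $3,5,1,6,7$ & $xv^2,\ z^3,\ xt^{12},\ x^3v$ & $z$ & $5,4,1,2$ & $*$ \\
2 & $10,12$ & $3,5,2,5,7$ & $xtv^2,\ z^2v,\ x^5,\ xt^6$ & $z$ & $2,4,1,1$ & $*$ \\
2 & $10,12$ & $3,5,3,4,7$ & $z^3,\ xv^3,\ xt^4,\ x^4t$ & $z$ & $3,3,2,1$ & \\
3 & $12,15$ & $1,4,5,6,11$ & $xt^3,\ z^4,\ zv^2,\ x^5tv$ & $x$ & $2,1,3,1$ & \\
3 & $12,15$ & $4,7,3,5,8$ & $xv^3,\ z^2v,\ zt^4,\ x^3z$ & $x$ & $1,1,1,1$ & $*$ \\
4 & $18,20$ & $7,9,5,6,11$ & $xt^4,\ x^3v,\ z^3,\ zv^3$ & $x$ & $1,1,1,1$ & \\ \hline
\multicolumn{7}{l}{$p = 3$} \\
2 & $4,6$ & $1,3,1,2,3$ & $xz^2,\ zv^2,\ zt^4,\ x^6t$ & $x$ & $2,7,3,2$ & \\
2 & $6,6$ & $1,1,2,3,5$ & $xv^2,\ zt^3,\ x^5t,\ z^4v$ & $x$ & $7,5,2,3$ & \\
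2 & $6,6$ & $3,3,1,2,3$ & $x^3,\ xz^2,\ zv^3,\ xt^4v$ & $x$ & $1,3,2,2$ & \\
2 & $6,8$ & $1,3,1,4,5$ & $xv^2,\ z^3,\ zt^2v,\ x^8t$ & $z$ & $3,2,5,1$ & \\
2 & $6,8$ & $1,3,2,3,5$ & $xtv^2,\ z^2v,\ x^9,\ xt^4$ & $z$ & $4,8,1,3$ & \\
3 & $6,9$ & $1,4,2,3,5$ & $z^2t,\ zv^2,\ zt^3,\ x^7v$ & $x$ & $1,3,2,1$ & \\
3 & $9,12$ & $2,5,3,4,7$ & $x^5v,\ xv^3,\ xt^4,\ z^2v$ & $z$ & $1,1,2,4$ & \\
4 & $8,12$ & $1,5,3,4,7$ & $xt^4,\ z^2t,\ zv^2,\ x^9v$ & $x$ & $2,3,5,1$ & \\
4 & $10,12$ & $3,5,1,6,7$ & $xv^2,\ x^3v,\ z^3,\ zt^{10}$ & $x$ & $4,2,3,1$ & \\
4 & $10,12$ & $3,5,2,5,7$ & $xtv^2,\ z^2v,\ x^5,\ zt^5$ & $x$ & $2,3,1,1$ & \\
4 & $12,14$ & $3,5,2,7,9$ & $xv^2,\ z^2v,\ zt^6,\ x^5t$ & $xt$ & $2,3,1,1$ & \\
5 & $10,15$ & $2,7,3,5,8$ & $xt^5,\ z^2t,\ zv^2,\ x^6v$ & $x$ & $1,2,3,1$ & \\ \hline
\end{longtable}
}

\begin{Prop} \label{prop:generic}
Let $X$ be a member of a family in \emph{Table~\ref{tab:deg}} whose coefficients are algebraically independent over $\mbQ$. Then $p$ divides the torsion order of a resolution of $X$.
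\end{Prop}

\begin{proof}
By (i) we can write $M_1 + \dots + M_4 - y^pM_0 = xg - zf$ with $\deg f = d_1$ and $\deg g = d_2$. Over $k = \overline{\mbF}_p$, consider
\[
X_0 = (wx + f = wz + g = 0).
\]
The weights of $x, z, t, v$ have greatest common divisor $1$, so there is a Laurent monomial $m$ of degree $\iota$ in these variables. Put
\[
Y = y/m, \qquad \chi_0 = xztv/(m^pM_0), \qquad \chi_i = M_i/(m^pM_0) \quad (1 \le i \le 4).
\]
Eliminating $w$ identifies the open set $(xztv \ne 0)$ of $X_0$ with $(Y^p = \chi_1 + \dots + \chi_4) \subset \mbA^1 \times \mbG_m^3$. Properties (ii), (iii) and (iv) give (a), (b) and (c), respectively. Let $X^\circ \subset \overline X$ and $\eta$ be as in Lemma~\ref{lem:form}.

Lift the two equations to the Witt ring of $k$, with algebraically independent coefficients. The lifted family is smooth along $X^\circ$. After a choice of field isomorphism, its geometric generic fiber is $X$. Let $N$ be the torsion order of a resolution of $X$. Push the relation $N(\delta - o) = 0$ forward to $X$. It is defined over a finite extension of the fraction field, so we can specialize it \cite[\S20.3]{Ful} and restrict it to $X^\circ$. The localization sequence then gives a rational equivalence
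\[
N\Delta_{\overline X} \sim Z_1 + Z_2 \quad \text{on } \overline X \times \overline X.
\]
Here $Z_1$ does not dominate the first factor, and the second projection maps $Z_2$ into the union of $\overline X \setminus X^\circ$ and a finite set.

Let these correspondences act on $H^0(\overline X, \Omega^2)$, from the second factor to the first (\cite{CR}; compare \cite[Lemma~2.2]{Tot}). The image of $\eta$ under $Z_1$ vanishes on a dense open set, so it is zero. A component of $Z_2$ acts by pullback to a resolution followed by pushforward. The pullback of $\eta$ is zero, because the image in the second factor is a boundary divisor or has dimension at most $1$. Hence $N\eta = 0$, and $p$ divides $N$.
\end{proof}

\subsection{Construction of fibrations}

Most of the families in this subsection are known to be non-solid by \cite{DG23}. We give a direct argument for all of them.

Suppose that $X \dashrightarrow \mbP^1$ is dominant and that the components of its general fiber are uniruled. Resolving the map and running a relative minimal model program over its Stein factorization shows that $X$ is not solid. By adjunction and \cite{MM}, a prime divisor $S$ on a normal projective $\mbQ$-factorial variety $P$ is uniruled if $-(K_P + S)$ is ample. This applies to the components of a surface in a well-formed weighted projective $3$-space whose degree is less than the sum of the weights.

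Let $w$ be a coordinate of the largest weight, and suppose that $\deg w < d_1 \le d_2 < 2\deg w$. Then $X$ contains the coordinate point of $w$. By quasismoothness at that point, we can choose coordinates so that
\begin{equation} \label{eq:normal}
X = (wx + f = wz + g = 0),
\end{equation}
where $x$ and $z$ are coordinates and $f$ and $g$ do not involve $w$. The same holds for $X_{6,6} \subset \mbP(1,2,2,3,3,3)$, after moving a point of $X \cap \mbP(3,3,3)$ to the coordinate point of $w$. Put $u = z/x$, which has weight $d_2 - d_1$. Eliminating $w$ and $z$ identifies the open set $(x \ne 0)$ of $X$ with that of the hypersurface
\[
G := (g - uf)|_{z = ux} = 0, \qquad \deg G = d_2.
\]

\begin{Lem} \label{lem:conic}
If $d_2 < 3\iota$, then $X$ is birational to a conic bundle.
\end{Lem}

\begin{proof}
A smooth $X_{2,2} \subset \mbP^5$ is rational. The other five families in \eqref{eq:six} have the form \eqref{eq:normal}. We may take $x$ and $z$ to be among the first three coordinates, one of which has weight $1$. The fourth and fifth coordinates have weight greater than $d_2/3$. So the general fiber of the projection to the first three coordinates is birational to the affine plane curve $(xg - zf = 0)$, which has degree at most $2$.
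\end{proof}

\begin{Lem} \label{lem:nonsolid}
The varieties in \emph{Theorem~\ref{mainthm}(4)} are not birationally solid.
\end{Lem}

\begin{proof}
Write $x_i$ and $x_i'$ for coordinates of weight $i$. In twelve of the $22$ families, the two smallest weights are $1$ and some $a < \iota$. The fibers of $x_a/x_1^a$ (of $x_1'/x_1$ if $a = 1$) are then uniruled, by adjunction on $X$. This is the criterion of \cite{CDG}.

For seven more families, we restrict $G$ to a general fiber of the function shown below. The result is a surface $S_e$ of degree $e$, where the ambient space has been put in well-formed shape.
\[
\begin{array}{lll}
X & \text{function} & \text{fiber} \\ \hline
X_{6,6} \subset \mbP(1,2,2,3,3,3) & u & S_6 \subset \mbP(1,2,2,3) \\
X_{9,12} \subset \mbP(2,3,3,4,5,7) & x_4/x_2^2 & S_4 \subset \mbP(2,1,1,1) \cong \mbP(2,3,3,3) \\
X_{10,12} \subset \mbP(2,3,4,5,5,7) & u/x_2 & S_{12} \subset \mbP(2,3,4,5) \\
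X_{12,14} \subset \mbP(2,3,4,5,7,9) & u/x_2 & S_{14} \subset \mbP(2,3,4,7) \\
X_{10,15} \subset \mbP(2,3,5,5,7,8) & x_3^2/x_2^3 & S_3 \subset \mbP^3 \cong \mbP(1,5,5,5) \\
X_{10,12} \subset \mbP(2,3,3,4,5,7) & x_3'/x_3 & S_6 \subset \mbP(1,1,3,2) \cong \mbP(2,2,3,4) \\
X_{18,20} \subset \mbP(4,5,6,7,9,11) & x_7/(ux_5) & S_{10} \subset \mbP(1,2,5,3) \cong \mbP(2,4,5,6)
\end{array}
\]
In the fifth row the coordinate of weight $1$ is $x_3/x_2$. In every row $e$ is less than the sum of the well-formed weights, so the fibers are uniruled.

In the last three families $x$ has weight $1$, and we set $x = 1$. The polynomial $G$ is at most quadratic in its variable of largest weight. The coefficient $\ell$ of the square of that variable is an affine linear function of the variables of weight $\iota$, among which is $u$. Take the fibers of $\ell$, or those of $u$ if $\ell$ is constant. On a fiber, give the remaining variables of weight $\iota$ the new weight $1$.
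\begin{itemize}
\item For $X_{6,8} \subset \mbP(1,2,2,3,3,5)$, give $x_3$ weight $2$. Then $G$ has degree at most $4$ on the fiber, which is birational to a surface of degree at most $4$ in $\mbP(1,1,1,2)$.
\item For $X_{10,12} \subset \mbP(1,2,3,4,5,9)$, give $x_4, x_5$ weights $2, 3$. For $X_{12,15} \subset \mbP(1,3,4,5,6,11)$, give $x_5, x_6$ weights $2, 3$. Since $\ell$ is constant on the fiber, $G$ has degree at most $6$ there. We get a surface of degree at most $6$ in $\mbP(1,1,2,3)$.
\end{itemize}
These fibers are uniruled as well.
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Part (4) is Lemma~\ref{lem:nonsolid}, and one direction of (3) is Lemma~\ref{lem:conic}. Suppose that $d_2 \ge 3\iota$, and let $p$ be the prime given by Table~\ref{tab:deg}.

Let $B$ be the open subset of an affine space that parametrizes the pairs of equations of quasismooth members of the family of $X$. The punctured affine cones form a smooth family over $B$, and so do their fixed loci under finite subgroups of $\mbG_m$. The images of these loci are proper over $B$, and they are finite in $X$. Hence the family of $3$-folds over $B$ is, \'etale locally, the product of $B$ with a smooth germ or an isolated cyclic quotient singularity. Its functorial resolution is therefore smooth and projective over $B$. The fibers are rationally connected by \cite{Zha}.

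The points of $B$ with algebraically independent coordinates are Zariski dense. By Proposition~\ref{prop:generic}, Theorem~\ref{thm:crit} applies with the prime $p$. It gives (1), (2) and the other direction of (3). Finally, a rational $3$-fold is birational to a conic bundle, so $X$ is irrational.
\end{proof}

\end{document}
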